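\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}.}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\title[Soliton resolution for general nonlinearities]{Soliton resolution at most times for massless wave equations with a general nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider wave equations and systems $\partial_t^2u-\Delta u=\nabla F(u)$ on $\RR^{1+3}$, where $F$ is any smooth potential that vanishes at the origin faster than the critical power $|u|^6$ and whose Hessian grows at most quadratically. We prove that every global solution with bounded energy norm decomposes, along a set of times of density one, into a free wave, finitely many solitary waves, and an error that tends to zero in the energy space. Below the energy of two solitary waves the decomposition holds at all times. No symmetry, sign, homogeneity or nondegeneracy assumption is made.
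\end{abstract}

\maketitle

\section{Introduction}
This article is about the large-time behaviour of semilinear wave equations and systems in three space dimensions:
\begin{equation}\label{NLW}
\Box u:=\partial_t^2u-\Delta u=f(u),\qquad f=\nabla F,\qquad u(t,x)\in\RR^m,\quad x\in\RR^3.
\end{equation}
Our only assumptions on the potential are
\begin{equation}\label{H}
F\in C^\infty(\RR^m),\qquad F(u)=O(|u|^7)\ \text{ as }u\to0,\qquad |D^2F(u)|\le C(1+|u|^2).
\end{equation}
We write $\vec u=(u,\partial_tu)$. The equation is locally well posed in $\HH=\dot H^1\times L^2$, with conserved energy
$$E(u)=E_L(u)-\int F(u)\,dx,\qquad E_L(u)=\frac12\|\vec u\|_{\HH}^2.$$
For a solution that is bounded in $L^\infty$, the growth condition in \eqref{H} can be arranged by truncating $F$. Our results therefore also apply to such solutions for nonlinearities like $u^7-u^9$.

For smooth $F$, the condition at the origin is equivalent to $F(u)=o(|u|^6)$. This places us in the zero-mass case of Berestycki and Lions \cite{BL} (see \cite{BrL} for systems). The stationary equation
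\begin{equation}\label{Ell}
-\Delta Q=f(Q),\qquad Q\in\dot H^1\setminus\{0\},
\end{equation}
typically has solutions, for example when $F(u)=u^8/(1+u^4)$. The Lorentz transform of $Q$ with velocity $\ell$, $|\ell|<1$, is a \emph{solitary wave} $Q_\ell(t,x)=Q_\ell(0,x-t\ell)$. The Pohozaev identities give
$$E(Q_\ell)=\frac{E(Q)}{\sqrt{1-|\ell|^2}},\qquad E(Q)=\frac13\int|\nabla Q|^2 .$$
Let $E_*$ be the infimum of $E(Q)$ over the solutions of \eqref{Ell}, with $E_*=+\infty$ if there is none. It is positive by the Sobolev inequality, since $|u\cdot f(u)|\lesssim|u|^6$.

Solitary waves and free waves are expected to account for all bounded dynamics, whatever the precise form of the nonlinearity (see for example \cite{KK}).

\begin{conj}[Soliton resolution]\label{C}
Let $u$ be a solution of \eqref{NLW} on $[0,+\infty)$ with
\begin{equation}\label{bound}
\sup_{t\ge0}\|\vec u(t)\|_{\HH}<\infty .
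\end{equation}
There is a solution $v_L$ of $\Box v_L=0$ with data in $\HH$ such that every sequence $t_n\to+\infty$ has a subsequence along which
\begin{equation}\label{expansion}
\Big\|\vec u(t_n)-\vec v_L(t_n)-\sum_{j=1}^J\vec U^j(0,\cdot-x_{j,n})\Big\|_{\HH}\to0,\qquad |x_{j,n}-x_{k,n}|\to\infty\quad(j\ne k),
\end{equation}
where $J\ge0$, $x_{j,n}\in\RR^3$, and $U^1,\dots,U^J$ are solitary waves.
\end{conj}

The profiles are allowed to depend on the sequence, because nothing is assumed on the structure of the set of solutions of \eqref{Ell}. Our main result proves the conjecture outside a set of times of density zero.

\begin{theo}\label{T:main}
Assume \eqref{H}, and let $u$ be a solution of \eqref{NLW} satisfying \eqref{bound}. There exist a free wave $v_L$ with data in $\HH$ and a measurable set $\mathcal T\subset[0,+\infty)$ with
$$\lim_{T\to+\infty}\frac{|\mathcal T\cap[0,T]|}{T}=1,$$
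such that every sequence $t_n\to+\infty$ in $\mathcal T$ has a subsequence along which \eqref{expansion} holds with solitary waves $U^j$. If $E(u)-E_L(v_L)<2E_*$, one can take $\mathcal T=[0,+\infty)$.
\end{theo}

In particular, all solutions satisfying \eqref{bound} scatter if and only if \eqref{Ell} has no solution.

Theorem \ref{T:main} rests on two further results. Let $S(t)$ be the free wave group on $\HH$. We call a solution $U$ \emph{non-radiative} if it is defined and bounded in $\HH$ for $t\in\RR$, and $S(-t)\vec U(t)\rightharpoonup0$ both as $t\to+\infty$ and as $t\to-\infty$. The first result involves no exceptional times.

\begin{theo}\label{T:all}
Under the assumptions of Theorem \ref{T:main}, $S(-t)\vec u(t)$ has a weak limit $\vec v_L(0)$ as $t\to+\infty$. Every sequence $t_n\to+\infty$ has a subsequence along which \eqref{expansion} holds with nonzero non-radiative solutions $U^j$. Moreover $J\le J_0$ and $|x_{j,n}|\le\kappa t_n+O(1)$, where $J_0$ and $\kappa<1$ depend only on $F$ and on the bound \eqref{bound}.
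\end{theo}

\begin{theo}\label{T:rig}
Assume \eqref{H}, and let $U\neq 0$ be non-radiative. If $\vec U(t_n,\cdot+x_n)$ converges in $\HH$ for some sequence $(t_n,x_n)$ with $|t_n|\to\infty$, then $U$ is a solitary wave.
\end{theo}

A solution on $\RR$ whose trajectory is precompact in $\HH$ modulo translations is non-radiative, by linear dispersion. Theorem \ref{T:rig} thus shows that it is zero or a solitary wave. So none of these equations has a finite-energy breather, whether periodic or almost periodic, standing or moving.

Two limitations should be stated. We do not prove that the exceptional set can be removed above the energy $2E_*$. What remains to be excluded is an infinite sequence of increasingly rare collisions that are asymptotically elastic. Also, the pure power $u^5$ does not satisfy \eqref{H}.

\medskip
We now compare with earlier work, which mostly concerns the energy-critical power. Our starting point is the article \cite{DKM19} of Duyckaerts, Kenig and Merle. They extract the radiation term for that equation by ruling out concentration near the light cone, and the derivative $\partial_tu+\partial_{x_1}u$ plays a central role in their argument, as it does in Section \ref{S:null}. With Jia, they then proved the resolution along one sequence of times \cite{DJKM}. For radial solutions the resolution is known at all times \cite{DKM13,DKM23,JL}. See also \cite{JLX} for a radial equation with a potential and \cite{DR} for radial critical systems. Without symmetry, solutions with precompact trajectory are classified in \cite{DKM16} under a nondegeneracy assumption. Chen, Holmer and Shen \cite{CHS} have recently obtained a one-soliton resolution at all times for the quintic equation, also under a nondegeneracy assumption, and have shown that the profile can indeed depend on the sequence of times. See \cite{Conf} for further results on that equation.

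In \cite{DJKM,DKM16}, solitary waves are produced by virial or Morawetz identities in which the potential energy cancels because the power is critical. For general $F$ we have no such identity. For Schr\"odinger equations in dimension at least five, Tao \cite{Tao} proved convergence to an attractor without identifying its elements. Theorem \ref{T:all} is a statement of this kind, and its proof uses the double Duhamel argument of \cite{CKSTT,Tao}. To our knowledge, Theorem \ref{T:main} is the first resolution result, even along one sequence of times, for translation-invariant wave equations with a general nonlinearity, without symmetry or size restriction. Our proof of Theorem \ref{T:rig} combines expansions at null infinity with unique continuation. This scheme was used for time-periodic vacuum space-times by Alexakis and Schlue \cite{AS}, following Papapetrou, and the unique continuation lemma is of the type proved by Alexakis and Shao \cite{ASh}.

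\medskip
The article is organized as follows. Section \ref{S:prel} collects standard facts. In Section \ref{S:null} we use the null-null component of the stress-energy tensor, which does not involve $F$, to bound the number of places where $u$ can be large on a null hypersurface. This makes the retarded and advanced Kirchhoff integrals converge absolutely. In Section \ref{S:conc} we deduce that $u$ concentrates along uniformly timelike chains of points, and that non-radiative solutions are smooth. Section \ref{S:rig} contains the main argument. The leading term at null infinity of $U(z+\cdot)-U$ depends linearly on $z\in\RR^4$. It is also bounded when $U$ is localized both at $0$ and at $z$. Going through all orders of decay, we find a direction in which $U$ is invariant. Theorem \ref{T:all} is proved in Section \ref{S:dec}, and Theorem \ref{T:main} follows by a recurrence argument in Section \ref{S:end}. The unique continuation lemma is in the appendix.

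\section{Preliminaries and notations}\label{S:prel}
Points of $\RR^4$ are written $z=(t,x)$, $z_n=(t_n,x_n)$, and so on. We denote by $B(z,r)$ the Euclidean ball of $\RR^4$ and by $\partial$ the space-time gradient, and we set $\jp z=(1+|z|^2)^{1/2}$ and $\tau_zh=h(z+\cdot)$.

\subsection{Linear wave equation}
A \emph{free wave} is a solution of $\Box v=0$ with data in $\HH$. It satisfies $\|v(t)\|_{L^6}\to0$ as $|t|\to\infty$, and $\vec v(t_n,\cdot+x_n)\rightharpoonup0$ whenever $|t_n|\to\infty$. We will use the Strichartz estimate \cite{GV}
\begin{equation}\label{Str}
\|v\|_{L^4_tL^{12}_x}\lesssim\|\vec v(t_0)\|_{\HH}+\|\Box v\|_{L^1_tL^2_x}.
\end{equation}
The advanced ($+$) and retarded ($-$) solutions of $\Box v=h$ are given by Kirchhoff's formula:
$$G^\pm h(z)=\jp{\mathsf E^\pm,\tau_zh}=\frac1{4\pi}\int_{\RR^3}h(t\pm|y|,x+y)\frac{dy}{|y|}.$$
For $\chi\in C^\infty(S^2)$ we define a distribution $\mathsf D_\chi$ by
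$$\jp{\mathsf D_\chi,h}=\frac1{8\pi^2}\int_{S^2}\chi(\omega)\int_{\RR^3}\partial_th(\omega\cdot y,y)\,dy\,d\omega .$$
It is homogeneous of degree $-2$ and of order at most one. Integration by parts in $\omega$ shows that it is smooth outside the lines $\RR(1,\omega)$, $\omega\in\supp\chi$. Integrating first in $\omega$ gives
\begin{equation}\label{plane}
\mathsf D_1=\mathsf E^+-\mathsf E^- .
\end{equation}

\subsection{Bounded solutions of the nonlinear equation}\label{SS:bounded}
By \eqref{H}, $D^kF(u)=O(|u|^{7-k})$ near $0$ for $k\le7$, and
$$|F(u)|\lesssim\min(|u|^7,|u|^4),\qquad|f(u)|\lesssim\min(|u|^6,|u|^3).$$
The map $f:\dot H^1\to L^2$ is Lipschitz on bounded sets. Existence, uniqueness, Lipschitz dependence on the data and the energy identities below therefore follow from the linear theory.

We fix $M>0$ and let $\SSS$ be the set of solutions, defined on $\RR$ or on a half-line $[t_0,+\infty)$, with $\sup_t\|\vec u(t)\|_\HH\le M$. In integrals, $u$ is extended by zero outside its domain. \emph{All constants may depend on $F$ and $M$.}

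If $u_n\in\SSS$ and the intervals of definition converge to an interval, then a subsequence converges to some $U\in\SSS$, in the sense that $\vec u_n(t)\rightharpoonup\vec U(t)$ in $\HH$ for each interior time $t$. We write $u_n\to U$. This implies convergence in $L^2_{\rm loc}$.

The symmetric tensor
\begin{gather*}
T^{00}=\tfrac12|\partial u|^2-F(u),\qquad T^{0j}=-\partial_tu\cdot\partial_ju,\\
T^{jk}=\partial_ju\cdot\partial_ku+\delta_{jk}\big(\tfrac12|\partial_tu|^2-\tfrac12|\nabla u|^2+F(u)\big)
\end{gather*}
is divergence free and bounded in $L^\infty_tL^1_x$. It satisfies the classical identity
\begin{equation}\label{null}
T^{\mu\nu}\xi_\mu\xi_\nu=|\partial_tu+\omega\cdot\nabla u|^2\qquad\text{for }\xi=(1,-\omega),\ |\omega|=1 .
\end{equation}

We will restrict solutions to light cones as follows. Let $0\le r_1<r_2$, and let $u$ be defined at the times $t_0\pm r_1$, $t_0\pm r_2$ (for one fixed sign). Put
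$$\phi(y)=u\big(t_0\pm\min(r_2,\max(r_1,|y|)),\,x_0+y\big),\qquad Y(r_1,r_2)=\int_{r_1<|y|<r_2}|\nabla\phi|^2 .$$
The Sobolev inequality and the energy flux identity give
\begin{equation}\label{flux}
\|\phi\|_{L^6}^2\lesssim\|\nabla\phi\|_{L^2}^2\lesssim1+Y,\qquad Y\le C+2\int_{r_1<|y|<r_2}|F(\phi)| .
\end{equation}
The linear energy inequality gives $Y\lesssim1$ if $r_2-r_1\le2$. We also have
\begin{equation}\label{trace}
|u(t,x)|^2\le\int_t^{t+1}\big(|u|^2+2|u||\partial_tu|\big)(s,x)\,ds .
\end{equation}

\subsection{A refined Sobolev inequality}
Let $\phi\in\dot H^1$, and let $\Omega$ be a union of unit lattice cubes $P\subset\RR^3$ on each of which $\|\phi\|_{L^2(P)}\le\eta$. Then
\begin{equation}\label{cubes}
\int_\Omega\min(|\phi|^7,|\phi|^4)\lesssim\eta\big(\|\nabla\phi\|_{L^2}^6+\|\nabla\phi\|_{L^2}^3\big).
\end{equation}
Indeed, if $\phi_P$ is the mean of $\phi$ on $P$, the integrand is $\lesssim|\phi_P|^7+|\phi-\phi_P|^4$ on $P$. It remains to sum the bounds $|\phi_P|^7\le\eta\int_P|\phi|^6$ and $\int_P|\phi-\phi_P|^4\lesssim\eta\|\nabla\phi\|_{L^2(P)}^3$.

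\section{Estimates on null hypersurfaces and the radiation term}\label{S:null}
By a \emph{null piece} we mean either a null hyperplane $\{z_0+(\omega\cdot y,y):y\in\RR^3\}$, $|\omega|=1$, or a dyadic piece of light cone $\{z_0+(\pm|y|,y):R\le|y|\le2R\}$, $R\ge1$. Integrals over a null piece are taken with respect to $dy$. We call $z$ an \emph{$\eta$-point} of $u$ if $\|u\|_{L^2(B(z,5))}\ge\eta$. A set is \emph{separated} if its points are at mutual distance at least $1$.

\begin{prop}\label{P:null}
Let $u\in\SSS$ and let $\Sigma$ be a null piece.
\begin{enumerate}
\item For $\eta>0$ and $h\ge1$, a separated set of $\eta$-points within distance $h$ of $\Sigma$ has at most $C_\eta h$ elements.
\item If $\Sigma$ is a piece of cone, then $\int_\Sigma|u|^6\le C$.
\end{enumerate}
\end{prop}

We first exclude waves travelling at the speed of light.

\begin{lemma}\label{L:light}
For each $\eta>0$ there are $h_0\ge5$ and $c>0$ with the following property. If $z$ is an $\eta$-point of $u\in\SSS$ and $u$ is defined on $B(z,h_0)$, then
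$$\int_{B(z,h_0)}|\partial_tu+\omega\cdot\nabla u|^2\ge c\qquad\text{for all }\omega\in S^2 .$$
\end{lemma}
\begin{proof}
Otherwise compactness gives, after a rotation, a nonzero solution of the form $\Phi(x_1-t,x')$ with $\Phi\in\dot H^1$. It satisfies $-\Delta_{x'}\Phi=f(\Phi)$. Multiply by $\mathbf 1_{a<x_1<b}\,\zeta(x'/R)\Phi$, where $\zeta$ is a cutoff function. By H\"older's inequality, the term containing $\nabla\zeta$ is $O((b-a)^{1/3}R^{-1/3})$. Let $R$, and then $b$, tend to infinity. Using the Sobolev inequality $\|\Phi\|_{L^6}\lesssim\prod_j\|\partial_j\Phi\|_{L^2}^{1/3}$ on a half-space, we get
$$Z(a):=\int_{x_1>a}|\nabla_{x'}\Phi|^2\lesssim\int_{x_1>a}|\Phi|^6\lesssim M^2Z(a)^2 .$$
Since $Z$ is continuous and tends to $0$ at $+\infty$, it vanishes identically. Hence $\Phi=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:null}]
\step{Proof of (1)}
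By the $L^6$ bound, a separated set of $\eta$-points has $O_\eta(1)$ elements in each unit interval of time. We may therefore discard the points $z$ such that $u$ is not defined on $B(z,h_0)$. In the case of a cone we may also assume that $R$ is large, depending on $\eta$, and that $h':=h+h_0\le R/10$.

Take $z_0=0$. Let $\psi(x)=\omega\cdot x$ or $\pm|x|$, according to the case, and $\xi=(1,-\nabla\psi)$. Choose a smooth nondecreasing $\beta$ with $|\beta|\lesssim h'$ and $\beta'=1$ on $[-2h',2h']$. For a hyperplane let $\zeta=1$. For a cone let $\zeta(x)\ge0$ equal $1$ for $R/2\le|x|\le3R$, with support in $R/4\le|x|\le4R$ and $|\nabla\zeta|\lesssim1/R$. By \eqref{null},
$$\partial_\mu\big(\beta(t-\psi)\,\zeta\,T^{\mu\nu}\xi_\nu\big)=\beta'\zeta\,|\partial_tu+\nabla\psi\cdot\nabla u|^2+\beta\,T^{\mu\nu}\partial_\mu(\zeta\xi_\nu).$$
For a hyperplane the last term vanishes, and we integrate over an arbitrary interval of time. For a cone it is $O(h'/R)$ in $L^\infty_tL^1_x$, and we integrate over the times $|t|\le3R$ at which $u$ is defined. In both cases
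$$\iint\beta'\zeta\,|\partial_tu+\nabla\psi\cdot\nabla u|^2\lesssim h' .$$
On each ball $B(z,h_0)$ under consideration, $\nabla\psi$ is constant up to $O(h_0/R)$. By Lemma \ref{L:light} each ball contributes at least $c/2$. The balls have bounded overlap, and (1) follows.

\step{Proof of (2)}
Let $\eta$ be small. Suppose that the part $r_1<|y|<r_2$ of $\Sigma$ lies in the domain of $u$ and contains no $\eta$-point. By \eqref{trace}, $\|\phi\|_{L^2(P)}\lesssim\eta^{1/2}$ for each unit cube $P$ that meets this annulus. Then \eqref{flux} and \eqref{cubes} give
$$Y\le C+C\eta^{1/2}(1+Y)^3 .$$
This also holds for $Y(r_1,r)$ with $r_1<r\le r_2$. By continuity in $r$, we get $Y\le2C$ once $\eta$ is fixed small enough. By (1), the values of $|y|$ at the $\eta$-points of $\Sigma$ are covered by $O(1)$ intervals of length $2$, and $Y\lesssim1$ on each of them. Summing, $Y\lesssim1$ on the whole part of $\Sigma$ where $u$ is defined. We conclude by \eqref{flux}.
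\end{proof}

We sum (2) over dyadic values of $R$. For $|y|\le1$ we use $|f(\phi)|\lesssim|\phi|^3$ and the Cauchy--Schwarz inequality. This gives, for all $u\in\SSS$, $z\in\RR^4$ and $R>0$,
\begin{equation}\label{tail}
G^\pm|f(u)|(z)\le C,\qquad\int_{|y|\ge R}|f(u)|(t\pm|y|,x+y)\frac{dy}{|y|}\le\frac CR .
\end{equation}
Furthermore,
\begin{equation}\label{cont}
u_n\to U,\ z_n\to z\quad\Longrightarrow\quad G^\pm f(u_n)(z_n)\to G^\pm f(U)(z),
\end{equation}
and the same holds with $|f|$ in place of $f$. To see this, translate so that $z_n=z$. The restrictions of $u_n$ to the cone are bounded in $L^6_{\rm loc}$, and converge in $L^2_{\rm loc}$ by \eqref{trace}. So the restrictions of $f(u_n)$ converge in $L^{7/4}_{\rm loc}$. Since $|y|^{-1}\in L^{7/3}_{\rm loc}$, \eqref{cont} follows from \eqref{tail}. By compactness, \eqref{cont} also shows that the functions $G^\pm f(u)$, $u\in\SSS$, are uniformly equicontinuous on the domain of $u$.

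Let $\NN\subset\SSS$ be the set of non-radiative solutions in $\SSS$.

\begin{prop}\label{P:rad}
Let $u\in\SSS$. There is a free wave $v_L$ such that $S(-t)\vec u(t)\rightharpoonup\vec v_L(0)$ as $t\to+\infty$, and
$$w:=u-v_L=G^+f(u).$$
A solution $U\in\SSS$ defined on $\RR$ belongs to $\NN$ if and only if
\begin{equation}\label{NR}
U=G^+f(U)=G^-f(U).
\end{equation}
If $t_n\to+\infty$ and $\tau_{z_n}u\to U$, then $U\in\NN$ and $\tau_{z_n}w\to U$ locally uniformly. The set $\NN$ is compact for locally uniform convergence.
\end{prop}
\begin{proof}
Let $v^T$ be the free wave with the same data as $u$ at time $T$. For $t<T$ we have $u=v^T+G^+(\mathbf 1_{t<T}f(u))$. By \eqref{tail}, the last term converges locally uniformly to $G^+f(u)$ as $T\to+\infty$. The free waves $v^T$ have bounded energy, so their data at time $0$ converge weakly. This proves the first assertion, and applying it in both time directions gives the second.

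For the third, write also $u=u_L+G^-f(u)$, where $u_L$ is a free wave. We have $\tau_{z_n}u_L\to0$ and $\tau_{z_n}v_L\to0$ in $L^2_{\rm loc}$, so it suffices to use \eqref{cont}. The compactness of $\NN$ follows from \eqref{cont} as well.
\end{proof}

\section{The concentration set}\label{S:conc}
\subsection{Timelike chains}
Let $u\in\SSS$ and $|h|\le|f(u)|$. Suppose that $|u|\le\vartheta$ at those points $z+(\pm|y|,y)$, $|y|\le D$, where $h\ne0$. Splitting the integral at $|y|=\min(D,\vartheta^{-2})$ and using \eqref{tail}, we obtain
\begin{equation}\label{small}
G^\pm|h|(z)\le C_0\big(\vartheta^2+1/D\big).
\end{equation}
We fix once and for all $\eps>0$ and $d\ge2$ such that
$$8C_0\eps\le1,\qquad C_0\Big(4\eps^2+\frac1{d-1}\Big)<\eps .$$
For $U\in\NN$, the \emph{concentration set} is $\Lambda=\{|U|\ge\eps\}$. For $u\in\SSS$ defined on $[0,+\infty)$, it is $\Lambda=\{|w|\ge\eps,\ t\ge T_0\}$, where $T_0$ is large, depending on $u$. In both cases we set
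$$\delta(z)=\frac1{1+\dist(z,\Lambda)},\qquad X(s)=\{x:(t,x)\in\Lambda\text{ for some }t\text{ with }|t-s|\le d\},$$
with $\delta=0$ if $\Lambda$ is empty. Note that $|\partial\delta|\le\delta^2$.

\begin{prop}\label{P:conc}
There are $\kappa\in(0,1)$ and $J_0$ such that the following holds in both cases, for all $s\in\RR$ and all $s\ge T_0$ respectively.
\begin{enumerate}
\item $X(s)$ is covered by at most $J_0$ unit balls with centers $x_j(s)\in X(s)$, and
\begin{equation}\label{cones}
\Lambda\subset\bigcup_j\big\{(t,x):|x-x_j(s)|\le\kappa|t-s|+C\big\}.
\end{equation}
\item For every null piece $\Sigma$ and every $K\ge1$,
\begin{equation}\label{delta}
\int\delta(s,x)^4dx\lesssim1,\qquad\int_{\Sigma\cap\{\delta\le1/K\}}\delta^5\lesssim\frac1K .
\end{equation}
\item If $U\in\NN$, then $|U|\le G^\pm|f(U)|\lesssim\delta$, and each point of $\Lambda$ is within distance $2d$ of a point where $|U|>2\eps$.
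\end{enumerate}
\end{prop}
By \eqref{cones}, if $\Lambda$ is nonempty then so is every $X(s)$.

\begin{proof}
\step{Step 1. Predecessors and successors}
Let $U\in\NN$ and $|U(z)|\ge\eps$. We claim that, for each sign, there is $z'$ with
\begin{equation}\label{next}
1\le\pm(t'-t)\le d,\qquad|x'-x|\le|t'-t|,\qquad|U(z')|>2\eps .
\end{equation}
Suppose that this fails for the minus sign, say. Consider the truncated cone $\{|x'-x|\le t-t'\le d\}$. If $|U|\le2\eps$ on this cone up to a time $t'\ge t-1$, then \eqref{NR} and \eqref{small} give $|U|<\eps$ on its section at time $t'$. By continuity we can increase $t'$ from $t-1$ to $t$. We get $|U(z)|<\eps$, a contradiction.

By Proposition \ref{P:rad} and compactness, if $T_0$ is large, the claim also holds for $w$ at points with $t\ge T_0$, with the conclusion $|w(z')|\ge\eps$. For the same reason, in both cases all points of $\Lambda$ are $\eta$-points for a fixed $\eta>0$. This gives the bound $J_0$.

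\step{Step 2. Proof of (1) and (2)}
Iterating \eqref{next}, we obtain a chain of points of $\Lambda$ through any given one. It extends to all times under consideration, with time steps between $1$ and $d$. Take two points of the chain, with differences $\Delta t>0$ and $\Delta x$, and choose $\omega\in S^2$ with $\omega\cdot\Delta x=|\Delta x|$. The function $t-\omega\cdot x$ is nondecreasing along the chain. Hence all intermediate points are within distance $\Delta t-|\Delta x|$ of one null hyperplane. They form a separated set, and Proposition \ref{P:null} gives
$$\Delta t/d\le C(1+\Delta t-|\Delta x|).$$
Thus $|\Delta x|\le\kappa\Delta t+1$ for some $\kappa<1$, which proves \eqref{cones}.

By \eqref{cones}, $\delta(s,x)\lesssim\max_j\jp{x-x_j(s)}^{-1}$, and the first bound in \eqref{delta} follows. By Proposition \ref{P:null}, $\Sigma\cap\{\delta\ge1/h\}$ is covered by $O(h)$ balls of radius $2h$, so its measure is $O(h^4)$. Summing over dyadic $h\ge K$ gives the second bound.

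\step{Step 3. Proof of (3)}
Let $\mu(D)=\sup\{|U(z)|:\dist(z,\Lambda)\ge D\}\le\eps$. By \eqref{small},
$$\mu(4D)\le C_0\big(\mu(D)^2+1/D\big)\le\mu(D)/8+C_0/D .$$
Hence $D\mu(D)$ is bounded, and $|U|\lesssim\delta$. One more application of \eqref{small} gives $G^\pm|f(U)|\lesssim\delta$. The last assertion is contained in \eqref{next}.
\end{proof}

\subsection{Regularity of non-radiative solutions}
\begin{lemma}\label{L:reg}
Let $U\in\NN$. Then $U$ is smooth, and for all $k\ge0$,
\begin{equation}\label{reg}
|\partial^kU|\le C_k\delta,\qquad|\partial^k(f(U))|\le C_k\delta^6 .
\end{equation}
Moreover, for every null hyperplane $\Sigma$,
\begin{equation}\label{Radon}
\int_\Sigma\partial_t(f(U))=0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $G_R$ be the part $|y|\le R$ of $G^-$. By \eqref{delta},
\begin{equation}\label{Gdelta}
G^-(\delta^5)\lesssim\delta,\qquad(G^--G_R)(\delta^5)\lesssim1/R .
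\end{equation}
(For the first bound, split the integral at $|y|=1/(4\delta(z))$.) Let $h\in\RR^4$, $|h|\le1$, and $W=\tau_hU-U$. Then
$$W=G^-(VW),\qquad V=\int_0^1Df(U+sW)\,ds,\qquad|V|\lesssim\delta^5 .$$

\step{Step 1. Lipschitz bound}
Iterating the equation once and using \eqref{Gdelta}, we get
$$|W|\le CG_RG_R|W|+CR^{-1}\|W\|_{L^\infty}.$$
The kernel of $G_RG_R$ is compactly supported, and it is bounded since $\mathsf E^-*\mathsf E^-$ is a multiple of the indicator function of a solid cone. Also $\|W\|_{L^2(B(z,1))}\lesssim|h|$ for all $z$. Taking $R$ large, we find $\|W\|_{L^\infty}\lesssim|h|$, and then $|W|\lesssim|h|\delta$ by \eqref{Gdelta}.

\step{Step 2. Higher derivatives}
Let $\|\cdot\|_k=\sup_z\|\cdot\|_{H^k(B(z,1))}$. We know that $\|U\|_1\lesssim1$. Assume $\|U\|_k\lesssim1$. Since $Df$ vanishes to order five at $0$, Moser's inequalities give $\|V\|_{H^k(B(z,1))}\lesssim\delta(z)^4$. Therefore
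$$\|VW\|_{H^j(B(z,1))}\lesssim\delta(z)^5\big(\|W\|_j+|h|\big),\qquad0\le j\le k .$$
By the energy inequality, $G_R$ gains one derivative in these norms. We estimate $G^--G_R$ by Minkowski's inequality and \eqref{Gdelta}, and obtain
$$\|W\|_k\le C_{k,R}\big(\|W\|_{k-1}+|h|\big)+C_kR^{-1}\big(\|W\|_k+|h|\big).$$
Since $\|W\|_{k-1}\lesssim|h|$, taking $R$ large gives $\|W\|_k\lesssim|h|$. Hence $\|U\|_{k+1}\lesssim1$.

All derivatives of $U$ are thus bounded. Interpolation with $|U|\lesssim\delta$ on unit balls gives $|\partial^kU|\lesssim\delta^{5/6}$, so that $|\partial^k(f(U))|\lesssim\delta^5$. Now \eqref{NR} and \eqref{Gdelta} give $|\partial^kU|\lesssim\delta$, and \eqref{reg} follows.

\step{Step 3. Proof of \eqref{Radon}}
By \eqref{delta}, the function $\mathcal R(a,\omega)=\int f(U)(a+\omega\cdot y,y)\,dy$ is bounded, together with $\partial_a\mathcal R$. By \eqref{plane} and \eqref{NR},
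$$\int_{S^2}\partial_a\mathcal R(t-\omega\cdot x,\omega)\,d\omega=0\qquad\text{for all }(t,x).$$
Test this identity against a Schwartz function $\varphi$. We find that the Fourier transform of $\partial_a\mathcal R$ in $a$ annihilates $(\lambda,\omega)\mapsto\hat\varphi(-\lambda,\lambda\omega)$. Every test function on $(\RR\setminus\{0\})\times S^2$ is of this form. So the Fourier transform of $\mathcal R$ is supported in $\{\lambda=0\}$. Being bounded, $\mathcal R$ does not depend on $a$.
\end{proof}

\section{Rigidity of non-radiative solutions}\label{S:rig}
For $R>0$, define the compact set
$$\NN_R=\big\{U\in\NN:|U(t,x)|\le\eps\text{ whenever }|x|\ge\kappa|t|+R\big\}.$$
By \eqref{cones}, every $U\in\NN$ belongs to some $\NN_R$. If $U\in\NN_R$, then $\tau_zU\in\NN_{R+2|z|}$. This section is devoted to the following result.

\begin{prop}\label{P:rig}
Let $U\in\NN\setminus\{0\}$. If the set $\{z\in\RR^4:\tau_zU\in\NN_R\}$ is unbounded for some $R$, then $U$ is a solitary wave.
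\end{prop}

\subsection{Decay of the derivatives outside a timelike cone}
Let $\Gamma_\alpha=\{|x|\le\alpha|t|\}$.

\begin{lemma}\label{L:symbol}
Let $U\in\NN_R$, $\kappa<\alpha<1$ and $k\ge0$. Then $|\partial^kU(z)|\le C_{k,\alpha,R}\jp z^{-1-k}$ outside $\Gamma_\alpha$.
\end{lemma}
\begin{proof}
Let $g=f(U)$. We prove by induction on $n\ge1$ that, for all $k$ and $\alpha$,
\begin{equation}\label{ind}
|\partial^kU|\lesssim\jp z^{-\min(k+1,n)}\qquad\text{outside }\Gamma_\alpha .
\end{equation}
For $n=1$ this follows from \eqref{reg}, since $\delta\lesssim\jp z^{-1}$ outside $\Gamma_\alpha$ by Proposition \ref{P:conc}(3). Assume \eqref{ind}, and let $\kappa<\alpha'<\alpha$. Since $f$ vanishes to order six,
\begin{equation}\label{indg}
|\partial^kg|\lesssim\jp z^{-5-\min(k+1,n)}\qquad\text{outside }\Gamma_{\alpha'} .
\end{equation}

\step{Step 1. Choice of a fundamental solution}
For $\chi\in C^\infty(S^2)$, let
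$$\mathsf K=\mathsf E^+-\mathsf D_\chi=\mathsf E^-+\mathsf D_{1-\chi}.$$
By \eqref{NR} and \eqref{Radon}, $U(z)=\jp{\mathsf K,\tau_zg}$. The integrals defining this pairing converge absolutely, also after differentiation in $z$. The first expression of $\mathsf K$ for $t\le0$, and the second for $t>0$, show that its singular support is contained in
$$Z=\{s(1,\omega):s\le0,\ \omega\in\supp\chi\}\cup\{s(1,\omega):s\ge0,\ \omega\in\supp(1-\chi)\}.$$

Let $e$ be a unit vector outside $\Gamma_{\alpha'}$. Let $A_\pm$ be the compact set of those $\omega\in S^2$ such that $e+s(1,\omega)\in\Gamma_{\alpha'}$ for some $s$ with $\pm s>0$. These two sets are disjoint. Otherwise $e$ would lie on a null segment with both ends in $\Gamma_{\alpha'}$. The ends cannot lie in the same half of this double cone, by convexity. They cannot lie in opposite halves either, since their difference would be timelike. We choose $\chi=1$ near $A_+$ and $\chi=0$ near $A_-$. Then $e+Z$ does not meet $\Gamma_{\alpha'}$. As $Z$ consists of null rays, $\dist(z',\Gamma_{\alpha'})\gtrsim\jp{z'}$ for $z'\in e+Z$.

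We can therefore choose a smooth $\zeta$, vanishing on $\Gamma_{\alpha'}$, with $|\partial^j\zeta(z')|\lesssim\jp{z'}^{-j}$, such that $\dist(z'-e,Z)\gtrsim\jp{z'}$ on the support of $1-\zeta$. The same $\chi$ and $\zeta$ work for nearby $e$. So finitely many choices suffice for all unit vectors outside $\Gamma_\alpha$.

\step{Step 2. The estimate}
Let $z=\rho e\notin\Gamma_\alpha$, with $\rho\ge1$. Write $g=g'+g''$, where $g'=\zeta(\cdot/\rho)g$. In the contribution of $g''$ to $\partial^kU(z)$, we move the derivatives onto $\mathsf K$, which is smooth there and homogeneous of degree $-2$. Since $\|g(t')\|_{L^1}\lesssim1$, this contribution is
$$\lesssim\int_\RR(\rho+|t'|)^{-2-k}dt'\lesssim\rho^{-1-k}.$$
For $g'$, we split $\partial^kg'$ into pieces supported where $|z'|\approx\rho_j=2^j\rho$, $j\ge0$. As $\mathsf K$ has order one, \eqref{indg} bounds the contribution of the $j$-th piece by $C\rho_j^3\rho_j^{-5-\min(k+1,n)}$. Summing in $j$, we obtain \eqref{ind} with $n+1$ in place of $n$.
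\end{proof}

\subsection{The leading term of a difference of two solutions}
Let $\OO=\{|x|\ge|t|\}$. The point of the next lemma is that a qualitative assumption yields uniform bounds.

\begin{lemma}\label{L:lead}
Let $n\ge1$, $U_1,U_2\in\NN_R$ and $W=U_1-U_2$. Assume that
\begin{equation}\label{order}
\lim_{r\to\infty}r^{n-1}W(\pm r,r\omega)=0\qquad\text{for both signs and all }\omega\in S^2 .
\end{equation}
Then, for all $k\ge0$,
\begin{equation}\label{ext}
|\partial^kW|\lesssim\jp z^{-n-k+1/2}\qquad\text{on }\OO,
\end{equation}
and there are functions $c_\pm$ on $S^2$ such that
\begin{equation}\label{lead}
|c_\pm|\lesssim1,\qquad|r^nW(\pm r,r\omega)-c_\pm(\omega)|\lesssim1/r\quad\text{for }r\ge1 .
\end{equation}
The constants depend only on $n$, $k$ and $R$.
\end{lemma}
\begin{proof}
We have $W=G^\pm g$ with $g=VW$ and $V=\int_0^1Df(U_2+sW)\,ds$. By Lemma \ref{L:symbol}, $|\partial^kV|\lesssim\jp z^{-5-k}$ on $\OO$, and \eqref{ext} holds for $n=1$. The two steps below prove the lemma by induction. By symmetry we treat only $t\ge0$.

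\step{Step 1. \eqref{order} and \eqref{ext} imply \eqref{lead}}
On $\OO$ we have $|\partial^kg|\lesssim\jp z^{-n-k-9/2}$. The retarded formula reads
$$4\pi W(r,r\omega)=\int\frac{g(r-|r\omega-x|,x)}{|r\omega-x|}\,dx .$$
It involves only points of $\OO$, because $\big|r-|r\omega-x|\big|\le|x|$. The region $|x|\ge r/2$ contributes $O(r^{-n-5/2})$. For $|x|<r/2$ the integrand is $sI(s,x)$, where $s=1/r$ and
$$I(s,x)=\frac{g(\theta(s,x),x)}{|\omega-sx|},\qquad\theta(s,x)=\frac{1-|\omega-sx|}s .$$
For $0\le s|x|\le1/2$, the function $\theta$ is smooth in $s$, with $|\theta|\le|x|$ and $|\partial_s^k\theta|\lesssim|x|^{k+1}$. Hence $|\partial_s^kI|\lesssim\jp x^{k-n-9/2}$. We expand $I$ in $s$ with a remainder of order $n$, which is integrable in $x$. Extending the integrals of the other terms to $\RR^3$ costs $O(r^{-n-5/2})$. Thus
$$4\pi W(r,r\omega)=\sum_{k=0}^{n-1}\frac{r^{-k-1}}{k!}\int_{\RR^3}\partial_s^kI(0,x)\,dx+O(r^{-n-1}).$$
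The coefficients are bounded, and those with $k<n-1$ vanish by \eqref{order}. This is \eqref{lead}.

\step{Step 2. If $c_\pm=0$, then \eqref{ext} holds with $n+1$ in place of $n$}
By Lemma \ref{L:symbol}, the functions $W(\rho\,\cdot)$, $\rho\ge1$, are bounded in every $C^k$ on compact subsets of $\OO\setminus\{0\}$. By interpolation, a power decay of their $L^2$ norms on a fixed Lipschitz domain passes to all derivatives in $L^\infty$, with an arbitrarily small loss in the exponent. The same is true for $\partial(W(\rho\,\cdot))$, and for restrictions to the cone.

In particular, \eqref{lead} with $c_+=0$ gives $|\nabla_y(W(|y|,y))|\lesssim|y|^{-n-2+1/8}$. The linear energy flux of $W$ through $\{t=|x|\ge\rho\}$ is therefore $O(\rho^{-2n-1+1/4})$.

Consider the region $\{t\ge0,\ |x|\ge\max(t,2\rho-t)\}$. There, $\|g\|_{L^1L^2}\lesssim\rho^{-n-2}$. The linear energy of $W$ on its section at time $t$ tends to $0$ as $t\to+\infty$, by Lemma \ref{L:symbol}. We integrate the energy identity backward from $t=+\infty$. The flux through $|x|=2\rho-t$ has a favourable sign, so
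$$\sup_{t\ge0}\int_{|x|\ge\max(t,2\rho-t)}|\partial W|^2dx\lesssim\rho^{-2n-1+1/4}.$$
Interpolation on $\{2\rho\le|x|\le4\rho,\ 0\le t\le|x|\}$ gives $|\partial^kW|\lesssim\rho^{-n-1-k+1/2}$ there, for all $k\ge1$. The case $k=0$ follows by radial integration from infinity.
\end{proof}

\subsection{Proof of Proposition \ref{P:rig}}
Put $W_z=\tau_zU-U$. Let $H_n$ be the set of $z\in\RR^4$ such that $W_z$ satisfies \eqref{order}. For $z\in H_n$, let $\Phi_n(z)=(c_+,c_-)$ be given by Lemma \ref{L:lead}. We view it as an element of the space of bounded functions on two copies of $S^2$. Then $H_1=\RR^4$ and $H_{n+1}=\{z\in H_n:\Phi_n(z)=0\}$.

\step{Step 1. $H_n$ is a vector space and $\Phi_n$ is linear}
Assume that $H_n$ is a vector space. Let $z\in H_n$, and fix $z'\in\RR^4$. We apply Taylor's formula to $W_z$ at $(\pm r,r\omega)$. We use \eqref{ext} for the derivatives of order $1$ to $n$, and Lemma \ref{L:symbol} for the remainder. This gives
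$$(\tau_{z'}W_z-W_z)(\pm r,r\omega)=O(r^{-n-1/2}).$$
Since $W_{z+z'}=\tau_{z'}W_z+W_{z'}$, the map $\Phi_n$ is additive. It is locally bounded by \eqref{lead}, hence linear. Its kernel $H_{n+1}$ is then a vector space.

\step{Step 2. $H_n\ne\{0\}$ for all $n$}
We show by induction that there are $R_n$ and an unbounded sequence $(z_k)$ in $H_n$ with $\tau_{z_k}U\in\NN_{R_n}$. For $n=1$ this is the assumption. Suppose that it holds for $n$, and increase $R_n$ so that $U\in\NN_{R_n}$. By the uniformity in Lemma \ref{L:lead}, the sequence $\Phi_n(z_k)$ is bounded. Since $\Phi_n$ is injective on the finite-dimensional space $H_n/H_{n+1}$, we can write $z_k=z_k'+O(1)$ with $z_k'\in H_{n+1}$. The sequence $(z_k')$ has the required property, with a larger radius.

\step{Step 3. Conclusion}
The decreasing sequence of vector spaces $H_n$ is eventually constant, so $\bigcap_nH_n$ contains a line $\RR e$. Let $z\in\RR e$. By \eqref{ext}, $W_z$ and its derivatives decay faster than any power on $\OO$. Also $|\Box W_z|\lesssim\jp{\cdot}^{-5}|W_z|$ there. By Lemma \ref{L:UC} in the appendix, $W_z=0$ on $\OO$. Thus $\tau_zU$ and $U$ have the same data at $t=0$, and they are equal.

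The set $\Lambda$ is nonempty by Proposition \ref{P:conc}(3), and it is invariant under $\RR e$. By \eqref{cones} we may take $e=(1,\ell)$ with $|\ell|\le\kappa$. Hence $U(t,x)=U(0,x-t\ell)$. Undoing the Lorentz contraction in the direction $\ell$ turns $U(0)$ into a solution of \eqref{Ell}.\qed

\begin{proof}[Proof of Theorem \ref{T:rig}]
Choose $M$ such that $U\in\NN$. By Lipschitz dependence on the data, $\tau_{z_n}U$ converges in $C([-d,d],L^6)$. Since $U$ is uniformly continuous, the sets $X(t_n)-x_n$ lie in a fixed ball. By \eqref{cones}, $\tau_{z_n}U\in\NN_R$ for a fixed $R$, and Proposition \ref{P:rig} applies.
\end{proof}

\section{Decomposition along an arbitrary sequence of times}\label{S:dec}
In this section we prove Theorem \ref{T:all}. From now on $u\in\SSS$ is defined on $[0,+\infty)$, and $v_L$, $w$, $\Lambda$, $\delta$ and $X$ refer to $u$. Profiles are provided by Proposition \ref{P:rad}. The difficulty is to show that they carry all the energy of $w$.

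\subsection{Splitting of the nonlinearity}
Suppose that $t_n\to+\infty$, $\tau_{z_n}u\to U$, and $\tau_{z_n}\delta\to\delta_\infty$ locally uniformly. A point where $|U|>2\eps$ belongs to $\Lambda-z_n$ for large $n$. So Proposition \ref{P:conc}(3) gives
\begin{equation}\label{limit}
|U|\le G^-|f(U)|\le C_1\delta_\infty .
\end{equation}
Let $\theta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $A\ge2C_1$ and $T\ge T_0$, define
$$g_1=\mathbf 1_{t\ge T}\,\theta\Big(\frac{|u|}{A\delta}\Big)f(u),\qquad g_2=\mathbf 1_{t\ge T}f(u)-g_1,$$
with $g_1=0$ if $\Lambda$ is empty. For $t>T$,
\begin{equation}\label{g1}
|g_1|\lesssim_A\delta^6,\qquad|\partial g_1|\lesssim_A\delta^5(|\partial u|+1).
\end{equation}

\begin{lemma}\label{L:split}
If $A$ and then $T$ are chosen large enough, $g_2\in L^1_tL^2_x$.
\end{lemma}
\begin{proof}
We first check that $G^-|g_1|\le A\delta$ for $t\ge T$. This is trivial if $\Lambda$ is empty. Otherwise we apply \eqref{small} with $D=1/(4\delta(z))$ and $\vartheta=6A\delta(z)$, and get
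$$G^-|g_1|\le36C_0(A\delta)^2+4C_0\delta .$$
If $A\ge8C_0$, this proves the claim wherever $A\delta\le1/(72C_0)$. At the other points $\delta$ is bounded below. By \eqref{cont}, \eqref{limit} and compactness, $G^-|f(u)|\le C_1\delta+o(1)$ as $t\to+\infty$, uniformly in $x$. So the claim holds at those points too if $T$ is large.

Let $q=(|u|-A\delta)_+$, and let $v^T$ be the free wave with data $\vec u(T)$ at time $T$. For $t\ge T$ we have $u=v^T+G^-g_1+G^-g_2$, hence
$$q\le|v^T+G^-g_2| .$$
Where $g_2\ne0$ we have $|u|\le2q$. H\"older's inequality then gives
$$\|g_2(t)\|_{L^2}\lesssim\|q(t)\|_{L^{12}}^4\Big(\int\min(q^7,q^4)\,dx\Big)^{1/6}.$$
By \eqref{delta}, $q(t)$ is bounded in $\dot H^1$. By \eqref{limit} and compactness, its $L^2$ norms on unit cubes tend uniformly to $0$ as $t\to+\infty$. So the last factor tends to $0$, by \eqref{cubes}. Now \eqref{Str} shows that the continuous function $N(T')=\|g_2\|_{L^1([T,T'],L^2)}$ satisfies
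$$N(T')\le o(1)\,(1+N(T'))^4,$$
where $o(1)\to0$ as $T\to+\infty$, uniformly in $T'\ge T$. For large $T$ we conclude that $N\le1$.
\end{proof}

We fix such $A$ and $T$, and put
$$a(t)=\int_T^tS(t-s)(0,g_1(s))\,ds,\qquad b(t)=-\int_t^{\infty}S(t-s)(0,g_1(s))\,ds .$$
By Duhamel's formula and Lemma \ref{L:split}, the integrals of $S(-s)(0,g_1(s))$ over bounded intervals are uniformly bounded in $\HH$. By Proposition \ref{P:rad}, the integral defining $b$ converges weakly, and
$$b(t)=\vec w(t)+o(1)\ \text{ in }\HH,\qquad S(-t)b(t)\rightharpoonup0\qquad(t\to+\infty).$$
Since $a-b$ is a free wave,
\begin{equation}\label{double}
\|\vec w(t)\|_\HH^2=\jp{a(t),b(t)}_\HH+o(1).
\end{equation}

\subsection{Interaction of the distant past with the distant future}
Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $D\ge D'\ge1$ and $t>T+D$, put $\tilde\chi(s)=\chi((s-t)/D')$ and
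\begin{align*}
a_D(t)&=\int_{t-D}^tS(t-s)(0,g_1(s))\,ds,\\
b_{D'}(t)&=-\int_t^{\infty}(1-\tilde\chi(s))\,S(t-s)(0,g_1(s))\,ds .
\end{align*}

\begin{lemma}\label{L:far}
$\jp{a(t)-a_D(t),\,b(t)-b_{D'}(t)}_\HH\to0$ as $D'\to\infty$, uniformly in $D\ge D'$ and $t>T+D$.
\end{lemma}
\begin{proof}
Before time $t$, the free wave with data $b(t)-b_{D'}(t)$ at time $t$ equals $G^+(\tilde\chi g_1)$. Since $S$ is unitary, the scalar product equals
$$\int_{T<t_1<t-D}g_1(z_1)\cdot G^+\big(\partial_t(\tilde\chi g_1)\big)(z_1)\,dz_1 .$$
We cut the domain of integration into unit cubes $P$, truncated at its ends, and choose $z_P\in P$. We cut $G^+$ by a smooth dyadic partition into pieces where $|y|\approx L$. Denote the resulting terms by $I_{P,L}$. They vanish unless $L\gtrsim t-t_P\ge D$. Let
$$\Sigma_{P,L}=\{z_P+(|y|,y):|y|\approx L,\ t_P+|y|\ge t-1\}.$$
By \eqref{g1}, $\|\partial_t(\tilde\chi g_1)\|_{L^2(B(z,2))}\lesssim\delta(z)^5$. Minkowski's inequality and \eqref{delta} give
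\begin{equation}\label{IPL}
|I_{P,L}|\lesssim\frac{\delta(z_P)^6}L\int_{\Sigma_{P,L}}\delta^5\lesssim\frac{\delta(z_P)^6}L,\qquad\sum_{P:\ t-t_P\lesssim L}\delta(z_P)^4\lesssim L .
\end{equation}
So each scale $L$ contributes $O(1)$. We improve this in two ways.

\step{Step 1. All but $O(1)$ scales contribute $O(L^{-2})$}
Let $c>0$ be small compared with $1-\kappa$. Suppose that $z_P$ and some $z_2\in\Sigma_{P,L}$ are both within distance $cL$ of $\Lambda$. By \eqref{cones} with $s=t$, there are $i,j$ such that
$$|x_P-x_i(t)|+|x_2-x_j(t)|\le\kappa(t_2-t_P)+4cL+C .$$
On the other hand $|x_2-x_P|=t_2-t_P\approx L$. For large $L$ this forces $|x_i(t)-x_j(t)|\approx L$. For given $t$, this holds for only $O(J_0^2)$ dyadic values of $L$.

For any other $L$ and every $P$, either $\delta(z_P)\lesssim1/L$, or $\delta\lesssim1/L$ on $\Sigma_{P,L}$. In both cases $|I_{P,L}|\lesssim L^{-3}\delta(z_P)^4$. By \eqref{IPL}, these scales contribute $O(D^{-2})$ in total.

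\step{Step 2. Each scale contributes $o(1)$}
By \eqref{IPL}, it suffices to prove that $L|I_{P,L}|\le o(1)\,\delta(z_P)^5$ uniformly as $D'\to\infty$. Suppose that this fails along a sequence. Then $t$ and $L$ tend to infinity, and $\delta(z_P)$ is bounded below, by \eqref{IPL}. By \eqref{g1}, we may assume that $\tau_{z_P}(\mathbf 1_Pg_1)$ converges in $L^2$ to some $\psi$. We have
$$LI_{P,L}=\int\sigma(y/L)\int_Pg_1(z_1)\cdot\partial_t(\tilde\chi g_1)\big(z_1+(|y|,y)\big)\,dz_1\,dy$$
for a fixed $\sigma\in C_c^\infty(\RR^3\setminus\{0\})$.

Fix $K\ge1$. By \eqref{delta}, any subset of $\Sigma_{P,L}\cap\{\delta\le1/K\}$ contributes $O(1/K)$ to the integral in $y$. By Proposition \ref{P:null}, the rest of $\Sigma_{P,L}$ is covered by $O(K)$ balls of radius $2K$. Pass to a subsequence and merge the balls that stay at bounded distance from each other. We obtain finitely many centers, whose mutual distances tend to infinity. For every large fixed $K'$, the balls of radius $K'$ in $y$ around these centers account for $LI_{P,L}$ up to $O(1/K)$, with a constant independent of $K'$.

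Translate one center to the origin and pass to a further subsequence. The cone converges locally to a null hyperplane with some direction $\omega$. The cutoffs $\sigma$ and $\tilde\chi$ converge to constants. The solution $u$ converges to some $U\in\NN$, and $g_1\to f(U)$ weakly in $H^1_{\rm loc}$, by \eqref{limit} and \eqref{g1}. Hence the contribution of this ball converges to a multiple of
$$\int\psi(z)\cdot\int_{|y|<K'}\partial_t(f(U))\big(z+(\omega\cdot y,y)\big)\,dy\,dz .$$
By \eqref{Radon} and dominated convergence, this tends to $0$ as $K'\to\infty$. Thus $\limsup L|I_{P,L}|\lesssim1/K$ along the subsequence, which is a contradiction for large $K$.
\end{proof}

\subsection{Proof of Theorem \ref{T:all}}
Let $t_n\to+\infty$. After extraction, we can choose points $x_{j,n}\in X(t_n)$, $1\le j\le J\le J_0$, whose mutual distances tend to infinity, and such that $X(t_n)$ stays within bounded distance of them. By \eqref{cones} with $s=T_0$, we have $|x_{j,n}|\le\kappa t_n+O(1)$. We may assume that $\tau_{(t_n,x_{j,n})}u\to U^j$. By Proposition \ref{P:rad} and the definition of $X$, $U^j\in\NN\setminus\{0\}$.

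After translation by $x_{j,n}$, each of $\vec w(t_n)$, $a(t_n)$ and $b(t_n)$ converges weakly to $\vec U^j(0)$. By \eqref{double}, the decomposition \eqref{expansion} will therefore follow from
\begin{equation}\label{goal}
\jp{a(t_n),b(t_n)}_\HH\to\sum_j\|\vec U^j(0)\|_\HH^2 .
\end{equation}
By \eqref{cones}, \eqref{limit} and \eqref{g1}, for each fixed $s$,
$$\Big\|g_1(t_n+s)-\sum_jf(U^j)(s,\cdot-x_{j,n})\Big\|_{L^2}\to0 .$$
Let $a_D^j$ and $b_{D'}^j$ be defined like $a_D(0)$ and $b_{D'}(0)$, with $f(U^j)$ in place of $g_1$. Up to $o(1)$ in $\HH$, $a_D(t_n)$ and $b_{D'}(t_n)$ are the sums of the translates of $a^j_D$ and $b^j_{D'}$. Hence
$$\big(\jp{a_D,b}_\HH+\jp{a-a_D,b_{D'}}_\HH\big)(t_n)\to\sum_j\Big(\jp{a_D^j,\vec U^j(0)}_\HH+\jp{\vec U^j(0)-a_D^j,b_{D'}^j}_\HH\Big).$$
Since $U^j$ is non-radiative, $\vec U^j(0)-a_D^j=S(D)\vec U^j(-D)\rightharpoonup0$ as $D\to\infty$. So for fixed $D'$, the right-hand side tends to $\sum_j\|\vec U^j(0)\|^2_\HH$ as $D\to\infty$. The left-hand side differs from $\jp{a(t_n),b(t_n)}_\HH$ by the quantity in Lemma \ref{L:far}. Letting $n$, then $D$, then $D'$ tend to infinity gives \eqref{goal}.\qed

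\section{Elimination of the other profiles and end of the proof}\label{S:end}
Extend $w$ by $w(t)=w(0)$ for $t<0$. It is bounded and uniformly continuous. So the closure $\XX$ of its translates, for locally uniform convergence, is a compact metrizable space on which $\RR^4$ acts continuously. Let $\mathcal W\subset\XX\cap\NN$ consist of $0$ and the solitary waves in $\XX\cap\NN$. Their speeds are at most $\kappa$, so $\mathcal W$ is closed.

\begin{lemma}\label{L:density}
Let $\CC\subset\XX\setminus\mathcal W$ be compact. Then the set
$$\{t\ge0:\tau_{(t,x)}w\in\CC\text{ for some }x\in\RR^3\}$$
has density zero.
\end{lemma}
\begin{proof}
\step{Step 1. An invariant measure}
Define measures $\mu_T$ on the locally compact space $\XX\setminus\{0\}$ by
$$\int\Psi\,d\mu_T=\frac1T\int_0^T\!\!\int_{\RR^3}\Psi(\tau_zw)\,dx\,dt,\qquad\Psi\in C_c(\XX\setminus\{0\}).$$
The support of $\Psi$ is covered by finitely many sets $\{U:|U(z_i)|>\eta\}$ with $\eta>0$. Since $w$ is bounded in $L^\infty_tL^6_x$, the inner integral is bounded uniformly in $t$. Hence every sequence $T_n\to\infty$ has a subsequence along which $\mu_{T_n}$ converges vaguely to a Radon measure $\mu$, and $\mu$ is invariant under translations. By Proposition \ref{P:rad}, $\mu$ is carried by $\NN$. The $L^6$ bound also gives
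\begin{equation}\label{mass}
\int|U(0,0)|^6\,d\mu(U)<\infty .
\end{equation}

\step{Step 2. $\mu$ is carried by $\mathcal W$}
For positive integers $R$ and $L$, consider the Borel set
$$\mathcal B=\{U\in\XX\cap\NN_R:\tau_zU\notin\NN_R\text{ whenever }|z|\ge L\}.$$
It does not contain $0$. By Proposition \ref{P:rig}, these countably many sets cover $(\XX\cap\NN)\setminus\mathcal W$. The translates of $\mathcal B$ by the lattice $L\mathbb Z^4$ are pairwise disjoint. Hence, by invariance,
$$L^4\int|U(0,0)|^6d\mu=\int\!\!\int_{[0,L]^4}|U(z)|^6\,dz\,d\mu\ge\int_{\mathcal B}\int_{\RR^4}|U(z)|^6\,dz\,d\mu .$$
A nonzero $U\in\NN$ is uniformly continuous and, by Proposition \ref{P:conc}, satisfies $|U|\ge\eps$ somewhere in every closed time interval of length $2d$. So the last inner integral is infinite, and \eqref{mass} gives $\mu(\mathcal B)=0$.

\step{Step 3. Conclusion}
The set $\CC'=\{\tau_{(0,x)}U:U\in\CC,\ |x|\le1\}$ is compact and disjoint from $\mathcal W$. If the lemma were false, we would have $\mu_{T_n}(\CC')\ge c>0$ along a sequence $T_n\to\infty$. Then $\mu(\CC')\ge c$, contrary to Step 2.
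\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix a metric on $\XX$. We apply Lemma \ref{L:density} to the compact sets $\CC_k=\{U\in\XX:\dist(U,\mathcal W)\ge1/k\}$. We obtain an increasing sequence of sets of times $B_k$, each of density zero. If $T_k\to+\infty$ fast enough, the set
$$\mathcal T=[0,+\infty)\setminus\bigcup_k\big(B_k\cap[T_k,+\infty)\big)$$
has density one. Let $t_n\to+\infty$ in $\mathcal T$. For any sequence $x_n$, every limit point of $\tau_{(t_n,x_n)}w$ lies in $\mathcal W$. The nonzero profiles $U^j$ of Theorem \ref{T:all} are such limit points, so they are solitary waves. This proves the first assertion.

For the second, note that \eqref{expansion} and $\|v_L(t)\|_{L^6}\to0$ imply
\begin{equation}\label{energy}
E(u)=E_L(v_L)+\sum_{j=1}^JE(U^j).
\end{equation}
Let $U\in\NN\setminus\{0\}$. We apply the first assertion to $U$, whose radiation term is zero. Along some sequence of times, $U$ decomposes into solitary waves. If there is at most one of them, Theorem \ref{T:rig} shows that $U$ is itself a solitary wave. Otherwise $E(U)\ge2E_*$ by \eqref{energy}. Thus every nonzero element of $\NN$ has positive energy, and those with energy less than $2E_*$ are solitary waves.

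If $E(u)-E_L(v_L)<2E_*$, then \eqref{energy} shows that the profiles given by Theorem \ref{T:all} along any sequence are solitary waves.
\end{proof}

\appendix
\section{Unique continuation from infinity}
The following lemma is a variant of the uniqueness theorems of \cite{ASh}. We include a short proof.

\begin{lemma}\label{L:UC}
Let $W$ be smooth on $\OO=\{|x|\ge|t|\}$, with $|\Box W|\le C\jp z^{-5}|W|$. Assume that $W$ and all its derivatives decay faster than any power of $|z|$ on $\OO$. Then $W=0$ on $\OO$.
\end{lemma}
\begin{proof}
In the interior of $\OO$ write $z=e^\sigma p$, where $\sigma\in\RR$ and $p$ belongs to the hyperboloid $\mathsf H=\{|x|^2-t^2=1\}$. Then
$$-\Box=e^{-2\sigma}(\partial_\sigma^2+2\partial_\sigma+\mathsf A),$$
where $\mathsf A$ is the wave operator of $\mathsf H$. It is symmetric for the Lorentz-invariant measure. The function $Y=e^\sigma W$ satisfies
\begin{equation}\label{A1}
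|(\partial_\sigma^2+\mathsf A-1)Y|\le Ce^{2\sigma}\jp{e^\sigma}^{-5}|Y|\le Ce^{-2|\sigma|}|Y| .
\end{equation}
Let $h(\sigma)$ satisfy $h'=\lambda(2+\tanh\sigma)$, with $\lambda$ large, and put $Z=e^hY$. The $L^2(\mathsf H)$ norms of $Y$, and of its derivatives in $\sigma$ and along the Lorentz vector fields, decay faster than any exponential as $\sigma\to+\infty$. They are bounded as $\sigma\to-\infty$. This justifies the integrations by parts below. We have
$$e^h(\partial_\sigma^2+\mathsf A-1)Y=\big(\partial_\sigma^2+h'^2+\mathsf A-1\big)Z-\big(2h'\partial_\sigma+h''\big)Z .$$
The first operator is symmetric. The second is antisymmetric and commutes with $\mathsf A$. We take the square of the $L^2(\RR\times\mathsf H)$ norm, keep only the cross term, and use \eqref{A1}:
$$\iint4h''|\partial_\sigma Z|^2+\big(4h'^2h''-h''''\big)|Z|^2\le C\iint e^{-4|\sigma|}|Z|^2 .$$
Here $h'\ge\lambda$, $h''\ge\lambda e^{-2|\sigma|}$ and $|h''''|\le4h''$. For large $\lambda$ this forces $Z=0$.
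\end{proof}

\end{document}
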